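# Dynamic Edge Coloring Without Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that colors the edges of a simple $n$-vertex graph of maximum degree $\Delta=\omega(\log n)$, under both insertions and deletions, and that never recolors an edge. On any polynomially long update sequence fixed in advance, it uses $(1+o(1))\Delta$ colors with high probability. This extends the online edge-coloring theorem, conjectured by Bar-Noy, Motwani, and Naor and proved by Blikstad, Svensson, Vintan, and Wajc, to fully dynamic graphs. Earlier fully dynamic algorithms with $(1+\varepsilon)\Delta$ colors guarantee at best $\mathrm{poly}(1/\varepsilon)$ recolorings per update.

## 1 Introduction

Vizing's theorem [Viz64] says that a simple graph of maximum degree $\Delta$ has a proper edge coloring with $\Delta+1$ colors. When the graph changes over time, staying close to this bound becomes difficult, because each color must be chosen before the later edges are known.

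Two lines of research address this difficulty. Online algorithms never change a color, but they assume that edges are never deleted. Dynamic algorithms support deletions, but they recolor existing edges. In this paper, we show that a nearly optimal palette requires neither concession.

**Edge coloring with insertions and deletions.** In the ***dynamic edge-coloring problem***, an initially empty graph on $n$ vertices undergoes edge insertions and deletions. The graph is always simple, and its maximum degree never exceeds a known bound $\Delta\le n$. The algorithm must keep the edges properly colored, and it has two objectives:

1. **Few Colors:** The palette should have size close to $\Delta$.
2. **Low Recourse:** An update should change the colors of few existing edges. The number of such changes is the ***recourse***. Coloring a newly inserted edge is free.

One can think of the edges as connections between ports, and of the colors as time slots. Recourse then counts the established connections that have to be interrupted.

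The ***greedy algorithm*** gives each new edge the first color that is absent from both endpoints. It has no recourse, but may use $2\Delta-1$ colors.

**Past work: No recourse, but no deletions.** Bar-Noy, Motwani, and Naor [BMN92] showed that greedy is optimal among randomized online algorithms when $\Delta=O(\sqrt{\log n})$. They conjectured that $(1+o(1))\Delta$ colors suffice when $\Delta=\omega(\log n)$. After a series of partial results, including [CPW19, BGW21, KLSST22], the conjecture was proved by Blikstad, Svensson, Vintan, and Wajc [BSVW24]. The same authors later obtained sharp degree thresholds for both deterministic and randomized algorithms [BSVW25]. These online guarantees concern insertions only.

**Past work: Deletions, at the price of recourse.** Duan, He, and Zhang [DHZ19] and Christiansen [Chr23] maintain $(1+\varepsilon)\Delta$ colors with update time, and hence recourse, $\mathrm{poly}(\log n,1/\varepsilon)$. For sufficiently large degrees, Bhattacharya, Grandoni, and Wajc [BGW21] reduced the expected recourse to $\mathrm{poly}(1/\varepsilon)$. Bhattacharya, Costa, Panski, and Solomon [BCPS24] obtained expected recourse $O(\varepsilon^{-4})$ together with update time $\mathrm{poly}(1/\varepsilon)$. Most recently, Ghaffari and Peng [GP26] achieved update time $\mathrm{poly}(1/\varepsilon)$ for all $\Delta$ above a threshold of $\tilde O(\varepsilon^{-2})$. Recourse has also been studied for larger palettes [SK26] and for forests [KNS26].

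All of these bounds for $(1+\varepsilon)\Delta$ colors in general graphs grow as $\varepsilon$ shrinks. There is a reason to expect this: some colorings cannot accommodate one more edge without $\Omega(\varepsilon^{-1}\log(\varepsilon n))$ changes [CHLPU18]. We are not aware of any earlier fully dynamic algorithm with $(1+o(1))\Delta$ colors and constant recourse, or with $1.99\Delta$ colors and no recourse.

### 1.1 This Paper: Deletions for Free

Our main result is that the conjecture of Bar-Noy, Motwani, and Naor remains true in the presence of deletions.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $\varepsilon\in(0,1]$, $N\ge n$, and $\Delta\ge C\varepsilon^{-81}\ln N$. There is a randomized dynamic edge-coloring algorithm that never recolors an edge and that, on any fixed sequence of at most $N$ updates, uses at most $(1+\varepsilon)\Delta$ colors in total with probability at least $1-N^{-3}$.*

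In particular, $\Delta+O(\Delta^{80/81}\log^{1/81}n)$ colors suffice for any polynomially long sequence. We have not tried to optimize the exponent. For longer sequences, occasional restarts give the following.

**Corollary 2.** *For every integer $c\ge1$ there is a constant $C_c$ such that, if $\Delta\ge C_c\,\varepsilon^{-81}\ln n$, then a coloring with at most $(1+\varepsilon)\Delta$ colors can be maintained at all times, on any fixed update sequence, with expected amortized recourse $O(n^{-c})$.*

**The obstacle: Spoiled randomness.** The color released by a deletion is not a fresh random color. It has already influenced the choices of other edges, and reusing it feeds that influence back into the system. The same edge may also disappear and reappear many times.

Spoiled randomness also arises in the work of Bender, Kuszmaul, Shi, and Silver on history-independent load balancing [BKSS26]. Their Two-Phase Swapping Procedure exchanges spoiled balls for stand-ins whose distribution does not depend on the earlier computation, and it covers any shortfall with dummy balls. Their recourse analysis compares two worlds and shows that the algorithm moves the discrepancy between them without amplifying it. Our approach resembles theirs in both respects, although we use none of their theorems and our algorithm is not itself history independent.

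**An algorithm for one color: Proxy and Pad.** In Section 3, we maintain a single color class. Whether a vertex is available for that color is a spoiled random variable. We therefore show its neighbors only a ***proxy***, which is a predetermined linear function of the vertex's own mean-zero coin errors. Dummy reservations absorb the mismatch between the proxy and the truth.

A deterministic stability lemma shows that this mismatch does not build up over time, provided that two sums over each neighborhood are small. Section 4 bounds these sums. Section 5 then obtains Theorem 1 by running the matching algorithm once per color.

**Ideas that we build on.** Analyzing online matching through martingales, without bounding correlations directly, is the approach of [BSVW24]. The rule that we modify is the one that is exact on forests, as used in [KLSST22]. The reduction from coloring to matching is due to Cohen, Peng, and Wajc [CPW19]. Bansal and Kuszmaul [BK22] handle deletions in load balancing by steering their process toward a simpler idealized one. Our stability lemma bounds the total motion of an averaging process, in the spirit of [Cha11].

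**The scope of the result.** The improvement is in recourse. Several of the earlier algorithms are faster than ours or allow smaller degrees. The assumption that the graph is simple is necessary: Appendix A shows that bipartite multigraphs require recourse $\Omega(1/\varepsilon)$.

## 2 Preliminaries

**Updates and copies.** The update sequence is fixed in advance, independently of the algorithm's coins, and is revealed one update at a time. ***Time $t$*** is the moment just after the $t$-th update.

Each insertion creates a new ***copy*** $e$ of a pair of vertices. We write $t_e$ for its insertion time. The copy is ***live*** from time $t_e$ up to, but not including, its deletion time. Let $E_u(t)$ be the set of copies incident to $u$ that are live at time $t$. Since the graph is simple, at most one copy of any pair is live at a time.

**Online matchings.** An ***online matching algorithm*** decides, irrevocably and at insertion time, whether each copy is ***matched***. The live matched copies must always form a matching.

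**Conventions.** For any quantity $x(t)$ that depends on time, we write
$$x(e):=x(t_e-1)$$
for its value just before $e$ is inserted. Constants in $O(\cdot)$ notation are absolute. Since we do not measure running time, we allow exact real arithmetic.

## 3 Maintaining One Color: Proxy and Pad

This section presents the Proxy and Pad Algorithm and proves the following guarantee.

**Theorem 3.** *There is an absolute constant $\lambda_0\ge100$ such that the following holds whenever $\lambda\ge\lambda_0$ and $N\ge n\ge D\ge\lambda^{80}\ln N$. On any fixed sequence of at most $N$ updates with maximum degree at most $D$, Proxy and Pad is an online matching algorithm that matches each copy with probability at least $(1-7/\lambda)/D$.*

We assume these hypotheses throughout Sections 3 and 4, and we set
$$Q:=(1+2/\lambda)D,\qquad \theta:=\lambda^{-3},\qquad p_u(t):=1-\frac{|E_u(t)|}{Q}.$$
Note that $1/\lambda\le p_u(t)\le 1$.

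### 3.1 Proxy and Pad Overview

**A first attempt.** We would like to match each copy with probability about $1/Q$. Let $I_u(t)$ indicate that $u$ is available, so that its expectation should be about $p_u(t)$. If the two endpoints of a new copy $e=uv$ were independent, we could match it with probability
$$\frac{I_u(e)}{Q\,p_u(e)}\cdot\frac{I_v(e)}{p_v(e)}.$$
From the viewpoint of $u$, the first factor is an ideal rate, and the second is a multiplier supplied by a neighbor.

If the multipliers that $u$ receives are slightly biased, then so is the availability of $u$. This biases the multipliers that $u$ supplies to others. With deletions, the loop can be traversed arbitrarily often, so an analysis cannot afford to lose even a constant factor per traversal.

**Cutting the loop with a proxy.** Each random decision at $u$ has a *coin error*, which is its outcome minus its probability. The proxy $F_u$ records what the availability of $u$ would be if every multiplier were $1$ and the coin errors stayed the same. Neighbors compute their multipliers from $F_u$ instead of $I_u$. Since coin errors have mean zero whatever the history, a bias received by $u$ is never passed on.

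**Padding with dummies.** A proxy is not exactly $0$ or $1$, so the two endpoints will disagree slightly about the probability of matching a copy. Each endpoint follows its own probability, using a shared coin. If only one endpoint accepts, then it holds a ***dummy reservation***: the copy is not matched, but that endpoint stays unavailable until the copy is deleted.

### 3.2 Proxy and Pad Full Description

When a copy $e$ is inserted, each endpoint $u$ receives a multiplier $b_{u,e}$, a probability $y_{u,e}$, and a decision $\xi_{u,e}\in\{0,1\}$. Its ***coin error*** is $\zeta_{u,e}:=\xi_{u,e}-y_{u,e}$. These values define
$$I_u(t):=1-\sum_{e\in E_u(t)}\xi_{u,e},\qquad \hat p_u(t):=1-\frac1Q\sum_{e\in E_u(t)}b_{u,e},\tag{1}$$
and the proxy
$$F_u(t):=1-\sum_{e\in E_u(t)}\left(\frac{F_u(e)}{Q\,p_u(e)}+\zeta_{u,e}\right).\tag{2}$$

Call time $t$ ***healthy*** if every vertex $u$ satisfies
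$$|F_u(t)-I_u(t)|\le\theta\qquad\text{and}\qquad|\hat p_u(t)-p_u(t)|\le\theta .$$
Let $\tau$ be the first unhealthy time, with $\tau=\infty$ if there is none. Time $0$ is healthy. The condition $t_e\le\tau$ says that all times before $t_e$ are healthy, so the algorithm can test it when $e$ arrives.

> **Algorithm 1: Proxy and Pad.**
>
> **To insert a copy $e=uv$:**
>
> 1. Set $b_{u,e}:=\dfrac{F_v(e)+\theta}{p_v(e)+\theta}$ and $b_{v,e}:=\dfrac{F_u(e)+\theta}{p_u(e)+\theta}$.
> 2. For $w\in\{u,v\}$, set $y_{w,e}:=\dfrac{I_w(e)\,b_{w,e}}{Q\,\hat p_w(e)}$ if $t_e\le\tau$, and set $y_{w,e}:=0$ otherwise.
> 3. Draw one fresh uniform $U_e\in[0,1)$. For $w\in\{u,v\}$, set $\xi_{w,e}:=\mathbf 1[U_e<y_{w,e}]$.
> 4. Match $e$ if and only if $\xi_{u,e}=\xi_{v,e}=1$.
>
> **To delete a copy:** Drop its terms from (1) and (2).

All quantities remain defined after time $\tau$, so the analysis never has to condition on health. We begin with some bounds that hold in every execution.

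**Fact 4.** *The algorithm has the following properties.*

*(a) If $t_e\le\tau$, then $0\le b_{u,e}\le2\lambda$, $|F_u(e)|\le2$, and $\hat p_u(e)\ge1/(2\lambda)$.*

*(b) We always have $0\le y_{u,e}\le4\lambda^2/D\le1$ and $|\zeta_{u,e}|\le1$. Given all earlier coins, $\zeta_{u,e}$ has mean $0$ and variance at most $4\lambda^2/D$.*

*(c) We always have $I_u(t)\in\{0,1\}$, so the live matched copies form a matching. Moreover, $\left|\sum_{e\in S}\zeta_{u,e}\right|\le4\lambda^2$ for every $S\subseteq E_u(t)$.*

*Proof.* A vertex can accept $e$ only if $I_u(e)\neq0$, so $I_u(t)\in\{0,1\}$ by induction. At a healthy time, every proxy therefore lies in $[-\theta,1+\theta]$. Together with $p_u(t)\ge1/\lambda$, this gives (a), and (b) follows. For the last claim, the sum of $\xi_{u,e}$ over $S$ lies in $[0,1]$, and the sum of $y_{u,e}$ lies in $[0,4\lambda^2]$. ∎

### 3.3 The Stability of a Single Vertex

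Both $F_u-p_u$ and $F_u-I_u$ will turn out to satisfy a recurrence of the same form. The next lemma bounds how much such a recurrence can amplify its input. The bound does not depend on the number of updates.

**Lemma 5 (Stability).** *Fix a vertex $u$ and a time $t^*$. Give each copy $e$ at $u$ with $t_e\le t^*$ a mass $a_e\ge0$, and suppose that*
$$r(t):=Q-\sum_{e\in E_u(t)}a_e\ \ge\ \frac{Q}{2\lambda}\qquad\text{for all }t\le t^*.$$
*Then there are numbers $g(0),\dots,g(t^*)$, determined by $u$, $t^*$, the updates, and the masses, with the following properties.*

*(a) If sequences $x$ and $\phi$ satisfy*
$$x(t)+\sum_{e\in E_u(t)}\frac{a_e}{r(e)}\,x(e)=\phi(t)\qquad\text{for all }t\le t^*,\tag{3}$$
*then $x(t^*)=\sum_{t\le t^*}g(t)\phi(t)$.*

*(b) We have $\sum_t|g(t)|\le2\lambda^2$, and the sum of $g$ over any interval has absolute value at most $1$.*

*Proof.* We define values $\psi(t)$ and $z_e$ by moving backward in time. Set $\psi(t^*):=1$, and set $z_e:=0$ for each $e\in E_u(t^*)$. Then, for $t=t^*,\dots,1$:

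- If update $t$ does not involve $u$, set $\psi(t-1):=\psi(t)$.
- If it deletes a copy $e$ at $u$, set $\psi(t-1):=\psi(t)$ and $z_e:=\psi(t)$.
- If it inserts a copy $e$ at $u$, so that $r(t-1)=r(t)+a_e$, set
$$\psi(t-1):=\frac{r(t)\psi(t)+a_ez_e}{r(t-1)}.$$

All of these values lie in $[0,1]$. In the insertion case,
$$\psi(t-1)-\psi(t)=\frac{a_e}{r(e)}\,\bigl(z_e-\psi(t)\bigr).\tag{4}$$
Finally, put $\psi(t^*+1):=0$ and $g(t):=\psi(t)-\psi(t+1)$. Sums of $g$ over intervals telescope, which proves the second half of (b).

**Proving (a).** Define
$$V(t):=\sum_{f\in E_u(t)}\frac{a_f}{r(f)}\,x(f)\,\bigl(z_f-\psi(t)\bigr).$$
Then $V(0)=0$, and (3) gives $V(t^*)=x(t^*)-\phi(t^*)$. A deletion leaves $\psi$ unchanged and removes a term equal to zero. If update $t$ inserts a copy at $u$, then (4) and (3) give
$$V(t)-V(t-1)=g(t-1)\Bigl(x(t-1)+\sum_{f\in E_u(t-1)}\frac{a_f}{r(f)}x(f)\Bigr)=g(t-1)\,\phi(t-1).$$
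For all other updates, both $V(t)-V(t-1)$ and $g(t-1)$ vanish. Summing over $t$, and using $g(t^*)=1$, proves (a).

**Proving (b).** At time $t$, place a mass $r(t)$ at the point $\psi(t)$, and place a mass $a_e$ at the point $z_e$ for each $e\in E_u(t)$. The total mass is $Q$. Let $\Phi(t)$ be the sum, over unordered pairs of these masses, of their product times their distance. Then $\Phi\ge0$ and
$$\Phi(t^*)=r(t^*)\bigl(Q-r(t^*)\bigr)\le Q^2/4.$$

Consider the step from $t$ back to $t-1$. Undoing a deletion splits one mass into two at the same point, which does not change $\Phi$. Undoing the insertion of $e$ merges the masses $r(t)$ and $a_e$ at their center of gravity. By the triangle inequality, their combined contribution with any third mass does not increase. Their contribution with each other disappears. Hence, by (4),
$$\Phi(t)-\Phi(t-1)\ \ge\ r(t)\,a_e\,|z_e-\psi(t)|\ =\ r(t)\,r(t-1)\,|g(t-1)|\ \ge\ \frac{Q^2}{4\lambda^2}\,|g(t-1)|.$$
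It follows that $\sum_{t<t^*}|g(t)|\le\lambda^2$. Adding $g(t^*)=1$ completes the proof. ∎

Our first application expresses the proxy in terms of coin errors. Write $Z_u(s):=\sum_{f\in E_u(s)}\zeta_{u,f}$.

**Lemma 6.** *For every $u$ and $t$, there are coefficients depending only on the update sequence such that*
$$F_u(t)-p_u(t)=\sum_{s\le t}g_u(s,t)\,Z_u(s)=\sum_{f\ni u}K_u(f,t)\,\zeta_{u,f},\tag{5}$$
*where the last sum is over all copies incident to $u$. They satisfy:*

*(a) $\sum_s|g_u(s,t)|\le2\lambda^2$.*

*(b) $|K_u(f,t)|\le1$ and $\sum_f|K_u(f,t)|\le2\lambda^2D$.*

*(c) The sum of $|K_u(f,t)|$ over the copies $f$ of any one pair is at most $2\lambda^2$.*

*(d) For every $j$, the last sum in (5), restricted to $t_f\le j$, always has absolute value at most $8\lambda^4$.*

*Proof.* We can write $p_u(t)=1-\sum_{e\in E_u(t)}p_u(e)/(Qp_u(e))$. Subtracting this from (2) shows that $x=F_u-p_u$ satisfies (3) with $a_e=1$, $r=Qp_u$, and $\phi=-Z_u$. Lemma 5 gives the first equality in (5), along with (a).

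The second equality holds with $K_u(f,t)$ defined as the sum of $g_u(s,t)$ over the times $s\le t$ at which $f$ is live. These times form an interval, so $|K_u(f,t)|\le1$. At each time, at most $D$ copies at $u$ are live, and at most one copy of any given pair is live. This proves the rest of (b) and (c).

Finally, the restricted sum in (d) equals
$$\sum_s g_u(s,t)\sum_{f\in E_u(s),\ t_f\le j}\zeta_{u,f},$$
so (d) follows from (a) and Fact 4(c). ∎

Part (c) is what controls reappearing edges. However often a pair is reinserted, the total influence of its copies on a proxy is bounded.

### 3.4 The Accuracy of the Proxies

We next show that the proxies stay close to the truth.

**Proposition 7.** *With probability at least $1-N^{-7}$, every time is healthy.*

The proof uses two sums that measure the bias in the multipliers received by $u$:
$$A_u(t):=\sum_{e\in E_u(t)}(b_{u,e}-1),\qquad B_u(t):=\sum_{e\in E_u(t)}\frac{F_u(e)}{p_u(e)}\,(b_{u,e}-1).$$
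The following lemma bounds them. Its proof, in Section 4, relies on Fact 4 and Lemma 6 and makes no assumption about health.

**Lemma 8.** *With probability at least $1-N^{-7}$, we have $|A_u(t)|\le\lambda^{-9}D$ and $|B_u(t)|\le\lambda^{-9}D$ for all $u$ and $t$.*

*Proof of Proposition 7.* Assume that the event in Lemma 8 occurs, and suppose for contradiction that $\tau<\infty$. Fix a vertex $u$. At every time $t$,
$$|\hat p_u(t)-p_u(t)|=|A_u(t)|/Q\le\lambda^{-9}\le\theta.\tag{6}$$
In particular, $\hat p_u(t)\ge1/(2\lambda)$ and $|1/\hat p_u(t)-1/p_u(t)|\le2\lambda^{-7}$.

Let $R:=F_u-I_u$ be the discrepancy between the proxy and the truth. By (1) and (2),
$$R(t)=\sum_{e\in E_u(t)}\left(y_{u,e}-\frac{F_u(e)}{Q\,p_u(e)}\right).$$
For $t\le\tau$, every copy in this sum has $y_{u,e}=(F_u(e)-R(e))\,b_{u,e}/(Q\hat p_u(e))$. Rearranging gives
$$R(t)+\sum_{e\in E_u(t)}\frac{b_{u,e}}{Q\,\hat p_u(e)}\,R(e)=\frac{B_u(t)}{Q}+\frac1Q\sum_{e\in E_u(t)}F_u(e)\,b_{u,e}\left(\frac1{\hat p_u(e)}-\frac1{p_u(e)}\right).$$
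By Fact 4(a), the right side has absolute value at most $\lambda^{-9}+2\cdot2\lambda\cdot2\lambda^{-7}\le9\lambda^{-6}$.

This is recurrence (3) with masses $a_e=b_{u,e}\ge0$ and $r=Q\hat p_u\ge Q/(2\lambda)$. Lemma 5 is deterministic, so we may apply it to these realized masses, with $t^*=\tau$. We obtain
$$|R(\tau)|\le2\lambda^2\cdot9\lambda^{-6}\le\theta.$$
This bound and (6) hold for every $u$. Thus time $\tau$ is healthy, a contradiction. ∎

### 3.5 Proving Theorem 3

*Proof of Theorem 3.* The algorithm is an online matching algorithm by Fact 4(c). Fix a copy $e=uv$. In this proof, the quantities $I$, $F$, $p$, and $\hat p$ are all evaluated at time $t=t_e-1$.

Let $H$ be the event that $t_e\le\tau$. Given the earlier coins, $e$ is matched with probability $\min(y_{u,e},y_{v,e})$. If $H$ holds and $I_u=I_v=1$, then $F_v+\theta\ge1$ and $\hat p_u\le p_u+\theta$. Therefore
$$y_{u,e}\ge\frac1{Q(p_u+\theta)(p_v+\theta)}\ge\frac{1-1/\lambda}{Q\,p_up_v},$$
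and the same bound holds for $y_{v,e}$. It follows that
$$\Pr[e\text{ is matched}]\ge\frac{1-1/\lambda}{Q\,p_up_v}\;\mathbb E[\mathbf 1_H\,I_uI_v].\tag{7}$$

To estimate the expectation, expand $F_u$ and $F_v$ using (5). Coin errors have mean zero, and errors belonging to different copies are uncorrelated by Fact 4(b). Only copies of the pair $uv$ contribute to the covariance, so Lemma 6(b,c) gives
$$\bigl|\mathbb E[F_uF_v]-p_up_v\bigr|\le\sum_{f\text{ a copy of }uv}|K_u(f,t)|\,|K_v(f,t)|\cdot\frac{4\lambda^2}{D}\le\frac{8\lambda^4}{D}.$$

On $H$, we have $I_uI_v\ge F_uF_v-3\theta$. We also always have $|F_uF_v|\le81\lambda^8$, by Lemma 6(d). Proposition 7 now yields
$$\mathbb E[\mathbf 1_HI_uI_v]\ \ge\ p_up_v-\frac{8\lambda^4}D-81\lambda^8N^{-7}-3\theta\ \ge\ p_up_v-4\theta\ \ge\ (1-4/\lambda)\,p_up_v .$$
Substituting into (7) gives a probability of at least $(1-1/\lambda)(1-4/\lambda)/Q\ge(1-7/\lambda)/D$. ∎

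## 4 Machinery for Analyzing Neighborhoods

In this section, we prove Lemma 8. The sum $A_u(t)$ is linear in the coin errors and is easy to control. Most of the work goes into $B_u(t)$, which is quadratic.

### 4.1 Linear Sums

All of our estimates come from the following consequence of Freedman's inequality (Appendix B).

**Lemma 9.** *For each copy $f$ and each endpoint $w$ of $f$, let $\gamma_{w,f}$ be determined by the update sequence and the coins drawn before $f$. Suppose that we always have $|\gamma_{w,f}|\le h$ and $\sum_{w,f}|\gamma_{w,f}|\le W$. Then, for every $\ell>0$, with probability at least $1-2e^{-\ell}$,*
$$\Bigl|\sum_{w,f}\gamma_{w,f}\,\zeta_{w,f}\Bigr|=O\Bigl(\lambda\sqrt{hW\ell/D}+h\ell\Bigr).$$

*Proof.* Order the copies by insertion time. A copy $f=ww'$ contributes a martingale difference of absolute value at most $2h$. By Fact 4(b), its conditional variance is at most $2(\gamma_{w,f}^2+\gamma_{w',f}^2)\cdot4\lambda^2/D$. These variances sum to at most $8\lambda^2hW/D$, so Theorem 14 applies. ∎

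For the rest of the section, fix $u$ and $t$, and let $S:=E_u(t)$ and $L:=10\ln N$. For $e\in S$, let $v_e$ be its other endpoint. The vertices $v_e$ are distinct. Define
$$X_e:=\frac{F_u(e)-p_u(e)}{p_u(e)},\qquad Y_e:=b_{u,e}-1=\frac{F_{v_e}(e)-p_{v_e}(e)}{p_{v_e}(e)+\theta},$$
so that
$$A_u(t)=\sum_{e\in S}Y_e,\qquad B_u(t)=A_u(t)+\sum_{e\in S}X_eY_e.\tag{8}$$

By Lemma 6, we can write $Y_e=\sum_{f\ni v_e}\beta_{e,f}\,\zeta_{v_e,f}$ with deterministic coefficients. Let $Y_e^j$ denote this sum restricted to $t_f\le j$. Then
$$|\beta_{e,f}|\le\lambda,\qquad\sum_f|\beta_{e,f}|\le2\lambda^3D,\qquad|Y_e^j|\le8\lambda^5.\tag{9}$$

**Lemma 10.** *Fix numbers $\omega_e\in[-1,1]$ and $0<\ell\le D$. With probability at least $1-2e^{-\ell}$,*
$$\Bigl|\sum_{e\in S}\omega_eY_e\Bigr|=O\bigl(\lambda^3\sqrt{D\ell}\bigr).$$

*Proof.* Since the $v_e$ are distinct, each coin error $\zeta_{w,f}$ appears in at most one $Y_e$. Apply Lemma 9 with $h=\lambda$ and $W=2\lambda^3D^2$. ∎

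### 4.2 The Quadratic Sum

The difficulty with $\sum_eX_eY_e$ is that a single coin at $u$ can affect every $X_e$. We split $X_e$ into two parts. The coarse part has few degrees of freedom, which permits a union bound. In the fine part, no single coin has much influence.

By Lemma 6, we have $X_e=\sum_sg_e(s)Z_u(s)$ for deterministic coefficients satisfying
$$\sum_s|g_e(s)|\le2\lambda^3.\tag{10}$$
Define the ***weight*** of time $s$ to be $\sum_{e\in S}|g_e(s)|$. The total weight is at most $2\lambda^3D$.

Let $\Lambda:=\sqrt{D/L}$. Declare time $0$ a ***checkpoint***, and scan forward. Declare $s$ a checkpoint whenever the times after the previous checkpoint, up to and including $s$, have total weight greater than $\Lambda$. A ***block*** consists of a checkpoint and the times that follow it before the next checkpoint. The non-checkpoint times of each block have total weight at most $\Lambda$, and the number of blocks is
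$$m\le1+2\lambda^3D/\Lambda=O\bigl(\lambda^3\sqrt{DL}\bigr).$$

Let $\bar s$ be the checkpoint of the block containing $s$. We split $X_e=\bar X_e+\tilde X_e$, where
$$\bar X_e:=\sum_sg_e(s)Z_u(\bar s),\qquad\tilde X_e:=\sum_sg_e(s)\bigl(Z_u(s)-Z_u(\bar s)\bigr).$$

**Claim 11.** *With probability at least $1-2e^{-L}$, we have $\left|\sum_e\bar X_eY_e\right|=O(\lambda^{10}D^{3/4}L^{1/4})$.*

*Proof.* Let $g_{e,i}$ be the sum of $g_e(s)$ over the $i$-th block. Since $|Z_u(s)|\le4\lambda^2$ by Fact 4(c),
$$\Bigl|\sum_e\bar X_eY_e\Bigr|\le4\lambda^2\sum_{i=1}^m\Bigl|\sum_eg_{e,i}Y_e\Bigr|=4\lambda^2\max_{\sigma\in\{\pm1\}^m}\sum_e\Bigl(\sum_i\sigma_ig_{e,i}\Bigr)Y_e .$$
For each fixed $\sigma$, the coefficient of $Y_e$ is deterministic and has absolute value at most $2\lambda^3$, by (10).

Apply Lemma 10, rescaled by $2\lambda^3$, with $\ell=L+m=O(\lambda^3\sqrt{DL})$. This value is at most $D$ because $L\le10\lambda^{-80}D$. A union bound over $\sigma$ has failure probability at most $2^m\cdot2e^{-L-m}\le2e^{-L}$. The resulting bound is
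$$O\bigl(\lambda^8\sqrt{D\ell}\bigr)=O\bigl(\lambda^{10}D^{3/4}L^{1/4}\bigr).\qquad∎$$

**Claim 12.** *With probability at least $1-6e^{-L}$, we have $\left|\sum_e\tilde X_eY_e\right|=O(\lambda^{8}D^{3/4}L^{1/4})$.*

*Proof.* Write $\tilde X_e=\sum_{f\ni u}\alpha_{e,f}\,\zeta_{u,f}$, where
$$\alpha_{e,f}:=\sum_sg_e(s)\bigl(\mathbf 1[f\in E_u(s)]-\mathbf 1[f\in E_u(\bar s)]\bigr).$$
Let $\tilde X_e^j$ denote this sum restricted to $t_f\le j$. Using (10), and counting as in the proof of Lemma 6, we get
$$\sum_f|\alpha_{e,f}|\le4\lambda^3D,\qquad\sum_{f\text{ a copy of }uv_e}|\alpha_{e,f}|\le4\lambda^3,\qquad|\tilde X_e^j|\le16\lambda^5.\tag{11}$$
The two indicators in $\alpha_{e,f}$ can differ only if $s$ is a non-checkpoint time in a block containing the insertion or the deletion of $f$. There are at most two such blocks, so for every $f$,
$$\sum_{e\in S}|\alpha_{e,f}|\le2\Lambda.\tag{12}$$

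Now expand each product $\tilde X_eY_e$, and group the terms according to which of the two coin errors comes later. This gives $\sum_e\tilde X_eY_e=T_1+T_2+T_3$, where
$$\begin{aligned}
T_1&:=\sum_{e\in S}\ \sum_{f\ni v_e}\tilde X_e^{t_f-1}\beta_{e,f}\ \zeta_{v_e,f},\\
T_2&:=\sum_{f\ni u}\Bigl(\sum_{e\in S}Y_e^{t_f-1}\alpha_{e,f}\Bigr)\zeta_{u,f},\\
T_3&:=\sum_{e\in S}\ \sum_{f\text{ a copy of }uv_e}\alpha_{e,f}\,\beta_{e,f}\ \zeta_{u,f}\,\zeta_{v_e,f}.
\end{aligned}$$
In $T_1$ and $T_2$, the coefficient of each coin error is determined by earlier coins. We bound each of the three terms using Lemma 9 with $\ell=L$.

**The term $T_1$.** Since the $v_e$ are distinct, (9) and (11) allow $h=O(\lambda^6)$ and $W=O(\lambda^8D^2)$. Thus $|T_1|=O(\lambda^8\sqrt{DL})$.

**The term $T_2$.** By (9), (11), and (12), we may take $h=O(\lambda^5\Lambda)$ and $W=O(\lambda^8D^2)$. Thus
$$|T_2|=O\bigl(\lambda^{8}\sqrt{\Lambda DL}+\lambda^5\Lambda L\bigr)=O\bigl(\lambda^8D^{3/4}L^{1/4}\bigr).$$

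**The term $T_3$.** Each copy $f$ occurs for at most one $e$. For that $e$, put $\gamma_f:=|\alpha_{e,f}\beta_{e,f}|$. By (9) and (11), we have $\gamma_f\le4\lambda^4$ and $\sum_f\gamma_f\le4\lambda^4D$. Also,
$$|\zeta_{u,f}\,\zeta_{v_e,f}|\le|\zeta_{u,f}|\le\zeta_{u,f}+2y_{u,f}\le\zeta_{u,f}+8\lambda^2/D.$$
Hence $|T_3|\le32\lambda^6+\sum_f\gamma_f\,\zeta_{u,f}$, which is $O(\lambda^6L)$ by Lemma 9.

Since $L\le D$, all three terms are $O(\lambda^8D^{3/4}L^{1/4})$. ∎

We can now combine the two claims.

*Proof of Lemma 8.* Apply Lemma 10 with $\omega_e=1$ and $\ell=L$, together with Claims 11 and 12. By (8), with probability at least $1-10N^{-10}$, both $|A_u(t)|$ and $|B_u(t)|$ are
$$O\bigl(\lambda^{10}D^{3/4}L^{1/4}\bigr)=O\bigl(\lambda^{-10}D\bigr),$$
where we used $L\le10\lambda^{-80}D$. For sufficiently large $\lambda_0$, this is at most $\lambda^{-9}D$. Both sums vanish at time $0$, and a union bound over the at most $N^2$ remaining pairs $(u,t)$ completes the proof. ∎

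## 5 From Matchings to Colorings

We now use the peeling reduction of [CPW19]. Since no decision is ever revised, the reduction carries over to deletions. We give the details for completeness.

### 5.1 The Algorithm

Set $\lambda:=\lambda_0/\varepsilon$ and $C:=\lambda_0^{81}$, so that the hypothesis of Theorem 1 reads $\Delta\ge\lambda^{81}\ln N$. Define
$$h:=\lceil\Delta/\lambda^2\rceil,\qquad k:=\lceil(1+40/\lambda)h\rceil,\qquad D_j:=\Delta-jh.$$
Let $J$ be the first index with $D_J\le\Delta/\lambda$. Then $k\le2h$, $Jh\le\Delta$, and $J\le\lambda^2$.

The algorithm runs $Jk$ independent instances of Proxy and Pad, each with its own color. The instances are arranged in a line and divided into ***rounds*** $0,\dots,J-1$ of $k$ instances each. Those in round $j$ use the degree bound $D_j$.

A new copy is inserted into the instances in order until one of them matches it, and it takes that instance's color. If no instance matches it, the copy is colored greedily from a separate reserve palette. A deletion is passed to every instance that received the copy. An instance whose degree bound is ever violated matches nothing from then on.

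The coloring is always proper, and no edge is ever recolored. It remains to bound the number of colors.

### 5.2 Proving Theorem 1

*Proof of Theorem 1.* Let $\mathcal E_j$ be the event that the copies left unmatched by rounds $0,\dots,j-1$ form a graph of maximum degree at most $D_j$ at all times. The event $\mathcal E_0$ always holds.

Fix $j<J$, and condition on coins for the earlier rounds under which $\mathcal E_j$ holds. Reveal the coins of round $j$ one instance at a time. The input to each instance is determined by the instances before it. It is therefore a fixed sequence of at most $N$ updates with maximum degree at most $D_j$. Since $D_j>\Delta/\lambda\ge\lambda^{80}\ln N$, Theorem 3 applies.

Fix a vertex $u$ and a time $t$. Say that an instance ***misses*** if it receives more than $D_{j+1}$ copies from $E_u(t)$ and matches none of them. An instance can match at most one of these copies, so their matching probabilities add. As $h/D_j\le2/\lambda$, the conditional probability of a miss is at most
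$$1-\frac{D_j-h}{D_j}\,(1-7/\lambda)\le9/\lambda.$$
The number of misses in the round is thus stochastically dominated by a binomial random variable of mean at most $18h/\lambda$.

Suppose that more than $D_{j+1}$ copies from $E_u(t)$ survive the round. Then fewer than $h$ instances matched such a copy, and all the others missed. This requires more than $k-h\ge40h/\lambda$ misses. By a Chernoff bound, its probability is at most $e^{-6h/\lambda}\le N^{-6}$.

A union bound over $u$, $t$, and $j$ shows that $\mathcal E_J$ holds with probability at least $1-N^{-3}$. In that case, greedy uses at most $2\Delta/\lambda$ reserve colors. The total number of colors is then at most
$$Jk+2\Delta/\lambda\ \le\ (1+40/\lambda)\Delta+\lambda^2+2\Delta/\lambda\ \le\ (1+43/\lambda)\Delta\ \le\ (1+\varepsilon)\Delta.\qquad∎$$

*Proof of Corollary 2.* Let $N:=2n^{c+2}$, and divide the updates into epochs of length $n^{c+2}$. Begin each epoch with a fresh run of the algorithm, into which the fewer than $n^2$ current edges are inserted. The first epoch starts from the empty graph, so restarts cost at most $n^{-c}$ amortized recourse.

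If a run is about to exceed its palette, abandon it. For the rest of the epoch, compute a $(\Delta+1)$-coloring by Vizing's theorem after each update. This fits in the palette because $\varepsilon\Delta\ge1$, and it adds at most $n^2N^{-3}$ expected recourse per update. ∎

## 6 Conjectures and Open Questions

We have shown that $(1+o(1))\Delta$ colors suffice, without recourse, for fully dynamic simple graphs with $\Delta=\omega(\log n)$. The lower-order term is probably far from optimal. We conjecture that $\Delta+\sqrt\Delta\,\mathrm{polylog}\,n$ colors suffice for polynomially long sequences.

For insertions only, randomized algorithms achieve $(1+o(1))\Delta$ colors as soon as $\Delta=\omega(\sqrt{\log n})$ [BSVW25]. It would be interesting to know whether deletions raise this threshold.

Finally, our proof needs an oblivious adversary, because the coefficients in Lemma 6 depend on future updates. Can an adversary that sees the colors force $(1+\Omega(1))\Delta$ colors from every algorithm without recourse, using polynomially many updates, when $\Delta=n^{\Omega(1)}$?

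## Appendix A: A Lower Bound for Multigraphs

Bipartite multigraphs can always be colored with $\Delta$ colors, yet Theorem 1 fails for them. The proof is a thickened version of the familiar parity argument for two-coloring a path.

**Proposition 13.** *Let $\Delta$ be even and $0<\varepsilon\le1/8$. There is a fixed update sequence on bipartite multigraphs with $O(1/\varepsilon)$ vertices and maximum degree $\Delta$ on which every algorithm with a palette of at most $(1+\varepsilon)\Delta$ colors has amortized recourse $\Omega(1/\varepsilon)$.*

*Proof.* Call a set of $\Delta/2$ parallel edges a ***link***. Consider a path of links with color sets $P_1,P_2,\dots$. Both $P_i$ and $P_{i+2}$ avoid $P_{i+1}$, so $|P_i\setminus P_{i+2}|\le\varepsilon\Delta$. Consequently, links that are $2d$ positions apart share at least $\Delta/2-d\varepsilon\Delta$ colors, and links that are $2d+1$ positions apart share at most $d\varepsilon\Delta$.

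Build two paths of $\ell:=\lfloor1/(8\varepsilon)\rfloor$ links each. Join them end to end by a connector that alternates between having one link and having two. Each switch takes $3\Delta/2$ updates.

For $d\le\ell$, consider the $d$-th link on each side of the connector. These two links share at least $3\Delta/8$ colors when the connector is short, and at most $\Delta/8$ when it is long. Each switch therefore recolors at least $\Delta/4$ of their edges, for a total of at least $\ell\Delta/4$. Repeating the switch gives amortized recourse $\Omega(\ell)$. ∎

## Appendix B: Freedman's Inequality

We use the following standard form of Freedman's inequality.

**Theorem 14 ([Fre75]).** *Let $M_1,\dots,M_T$ be a martingale difference sequence with respect to a filtration $(\mathcal F_j)$. Suppose that, almost surely, $|M_j|\le h$ for all $j$ and $\sum_j\mathbb E[M_j^2\mid\mathcal F_{j-1}]\le\sigma^2$. Then, for every $x>0$,*
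$$\Pr\Bigl[\Bigl|\sum_jM_j\Bigr|\ge x\Bigr]\le2\exp\left(-\frac{x^2}{2(\sigma^2+hx)}\right).$$
*In particular, for every $\ell>0$, we have $\left|\sum_jM_j\right|\le2\sigma\sqrt\ell+2h\ell$ with probability at least $1-2e^{-\ell}$.*
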